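\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\widehat{\C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A trichotomy for matings]{Matings of polynomials of arbitrary degree: a trichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

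\begin{abstract}
We show that in every degree $d\ge2$, an open dense set of pairs of polynomials in the support of the bifurcation measure splits into three open regions. In the first, no pair is topologically mateable. In the second, almost every pair is topologically but not conformally mateable. In the third, almost every pair is conformally mateable. The first and third regions are always non-empty, and the second is non-empty exactly when $d\geq3$. On postcritically finite pairs, the regions correspond to the different kinds of Thurston obstruction. The main tool is a stability theorem for Thurston's iteration which allows infinite postcritical sets. An appendix gives examples in each region.
\end{abstract}
\maketitle

\section{Introduction}

Mating glues two polynomials of the same degree along their Julia sets, and the basic problem is to decide when the result is a rational map \cite{Questions}. Two things can go wrong. The glued space may fail to be a sphere, or it may be a sphere with no invariant complex structure. For postcritically finite quadratic polynomials, Rees, Shishikura and Tan \cite{Tan,Shishikura} proved that only the first failure occurs, and that it occurs exactly for pairs in conjugate limbs of the Mandelbrot set.

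In higher degree, the known criteria concern special families. Obstructions reduce to Levy cycles for two unicritical polynomials \cite{Tan}, for two cubics which each have a fixed critical point \cite{SharlandI,SharlandII}, and when one polynomial has core entropy zero \cite{Park}; see also \cite{Luo}. Shishikura and Tan \cite{ST} found cubic pairs for which the second failure occurs. Beyond the postcritically finite case, conformal matings have been constructed for geometrically finite polynomials \cite{HT}, for Siegel polynomials \cite{YZ}, and for certain pairs in which one map is the basilica or the double basilica \cite{AY,AR}. All these families have zero bifurcation measure. A polynomial chosen at random for that measure has critical orbits which are dense in its Julia set, so neither Thurston's theorem nor its extension to subhyperbolic maps \cite{CT} applies.

This paper treats arbitrary degree, with all critical points free. We show that on an open dense set of pairs the outcome of mating is locally constant, and that polynomials with dense critical orbits behave like their postcritically finite neighbours. In particular, two random polynomials of any degree are conformally mateable with positive probability, and the phenomenon found by Shishikura and Tan has positive probability in every degree $d\ge3$.

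\subsection{Thurston's Theorem}

All branched coverings and homeomorphisms preserve orientation, and the maps that we iterate have a fixed degree $d\ge2$. Distances are spherical, and $\|u-v\|=\sup_x\dist(u(x),v(x))$. A \emph{Thurston map} is a branched self-covering $F$ of a sphere whose postcritical set $P_F$ is finite.

A \emph{multicurve} $\Gamma=\{\gamma_i\}$ is a system of disjoint, non-peripheral, pairwise non-isotopic simple closed curves in the complement of $P_F$. The $(i,j)$ entry of its matrix is the sum of $1/\deg(F\colon\gamma'\to\gamma_j)$ over the components $\gamma'$ of $F^{-1}(\gamma_j)$ isotopic to $\gamma_i$. We call $\Gamma$ an \emph{irreducible obstruction} if this matrix is irreducible with leading eigenvalue at least $1$.

\begin{thm}[Thurston; see \cite{DH,ST}]\label{t:thurston}
A Thurston map with at least five postcritical points is equivalent to a rational map if and only if it has no irreducible obstruction.
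\end{thm}

A \emph{Levy cycle} is a cyclically ordered multicurve in which each curve is isotopic to a degree one preimage of the next. The \emph{removable} Levy cycles are the harmless ones: they bound disks which can be collapsed to points. We only need the following characterisation, which the reader may take as the definition.

\begin{prop}[\cite{ST}; see also \cite{SharlandI}]\label{p:removable}
An irreducible obstruction $\Gamma$ is a removable Levy cycle if and only if the complement of $\Gamma$ has a disk component $D$ such that every component of every $F^{-n}(D)$ is a disk.
\end{prop}

This property of $D$ passes to subdisks. It is therefore enough to verify it for one side of one curve of $\Gamma$.

Thurston's iteration makes sense for any branched covering $G$ of $\CC$. Put $\phi_0=\id$. By uniformisation, there are unique rational maps $R_k$ and homeomorphisms $\phi_{k}$ fixing $0,1,\infty$ such that
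\begin{equation}\label{e:iteration}
\phi_k\circ G=R_k\circ\phi_{k+1}\qquad(k\ge0).
\end{equation}

\subsection{Background on branched coverings}

A \emph{chain} is a sequence $(G_j)_{j\ge0}$ of branched coverings of $\CC$, and we write $G^n=G_{n-1}\circ\dots\circ G_0$. A single map is regarded as a constant chain. A \emph{pullback of order $n$} of a domain is a component of its preimage under $G^n$. We denote by $W_n(x,s)$ the pullback of order $n$ of the ball $B(G^n(x),s)$ which contains $x$.

The \emph{criticality} of a pullback $W$ of order $n$ is the number of $i\in[0,n)$ for which $G^i(W)$ contains a critical point of $G_i$. A point $x$ is \emph{$(s,N)$-conical} if $W_n(x,s)$ has criticality at most $N$ for infinitely many $n$. It is \emph{$s$-conical} if this holds for some $N$.

\begin{defn}
A branched covering $H$ with at least five postcritical points is \emph{tame} if there are $s>0$ and $N$ such that
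\begin{itemize}
\item $H$ is \emph{expanding}, that is, $\sup_x\diam W_n(x,s)\to0$;
\item every point is $s$-conical, and every point with dense orbit is $(s,N)$-conical.
\end{itemize}
\end{defn}

An expanding Thurston map with at least five postcritical points and no periodic critical point is tame, since the images of a pullback of a small ball meet each critical point at most once. Postcritically finite rational maps without periodic critical points are expanding \cite{BM}.

\begin{lem}\label{l:factor}
Suppose that branched coverings $H_n$ converge uniformly to a rational map $R$. Write $H_n=S_n\circ h_n$, where $S_n$ is rational and $h_n$ is a homeomorphism fixing $0,1,\infty$. Then $h_n\to\id$ and $S_n\to R$ uniformly.
\end{lem}

\begin{proof}
Let $D\Subset D'$ be disks whose closures contain no critical value of $R$. For large $n$, the map $H_n$ has degree one over $D$ on each of the $d$ components of $R^{-1}(D')$. Its local degrees are positive and its total degree is $d$. So it has $d$ inverse branches on $D$, and they converge to those of $R$.

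Let $Y$ be the complement of the $R$-preimage of the critical values of $R$. We obtain injective maps $\iota_n\to\id$, defined on an exhaustion of $Y$, with $H_n\circ\iota_n=R$. The maps $h_n\circ\iota_n$ are univalent. Normalise them, for the moment, to fix three points of $Y$. Every limit is then univalent on $Y$, hence M\"obius, hence the identity. Thus $h_n\to\id$ locally uniformly off a finite set. Since the $h_n$ are homeomorphisms, the convergence is uniform. It persists when we restore the original normalisation, and $S_n=H_n\circ h_n^{-1}\to R$.
\end{proof}

Every branched covering is a rational map precomposed with a homeomorphism. So the lemma shows that the critical set depends continuously on the covering.

A \emph{near-homeomorphism} is a uniform limit of homeomorphisms between spheres. It is onto, and preimages of connected sets are connected. If $q=\lim q_n$ is a near-homeomorphism and $q\circ G=H\circ q$, then $q_nGq_n^{-1}\to H$. Hence $q$ maps the critical set of $G$ onto that of $H$.

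\subsection{Background on matings}

A polynomial is \emph{Misiurewicz} if all its finite critical points are strictly preperiodic. Let $X_d$ be the closure of the set of monic centred Misiurewicz polynomials of degree $d$. Thus $X_2$ is the boundary of the Mandelbrot set. We call $f\in X_d$ \emph{typical} if its filled Julia set is locally connected with empty interior, and the orbit of each finite critical point is dense in it. Dujardin and Favre \cite{DF} proved that $X_d$ is the support of the bifurcation measure $\mu_{\rm bif}$, and that $\mu_{\rm bif}$-almost every polynomial is typical. A pair is called Misiurewicz, or typical, if both its members are.

Compactify two copies of $\C$ by circles of directions, and glue the direction $t$ of the first to the direction $-t$ of the second. This gives a sphere $\Sigma$ with an equator. The \emph{formal mating} $F=f\uplus g$ acts as $f$ and $g$ on the two hemispheres, and as $m_d\colon t\mapsto dt$ on the equator. It depends continuously on $(f,g)$.

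The \emph{ray of angle $t$} in $\Sigma$ is the closure of the union of the two external rays which meet at the point $t$ of the equator. We label the external rays of $g$ by these equatorial angles. \emph{Ray classes} are the classes of the smallest equivalence relation for which each ray lies in one class. A Misiurewicz or typical pair is \emph{topologically mateable} if collapsing the ray classes gives a sphere. It is \emph{conformally mateable} if, in addition, the map induced by $F$ is topologically conjugate to a rational map $R$. By \cite{Youngs}, this means that $\pi\circ F=R\circ\pi$ for some rational $R$ and some near-homeomorphism $\pi$ whose fibres are the ray classes. A closed loop of rays rules out topological mateability; see \cite{MP}.

\subsection{Statement of the Main Theorems}

We say that a point \emph{lingers} in a set if its orbit contains arbitrarily long strings of consecutive points in that set. Our first result is a local form of Thurston's theorem.

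\begin{mthm}\label{m1}
Let $R$ be a tame rational map and $\beta$ a fixed point of $R$. There is a neighbourhood $B_0$ of $\beta$ such that, for each $\eps>0$, every branched covering $G$ sufficiently close to $R$ has the following properties.
\begin{enumerate}
\item[(a)] The iteration \eqref{e:iteration} satisfies $\|\phi_k-\id\|<\eps$ and $\|R_k-R\|<\eps$ for all $k$.
\item[(b)] If $G$ is a Thurston map, then all its irreducible obstructions are removable Levy cycles.
\item[(c)] If every critical point of $G$ lingers in $B_0$, then $\phi_k$ converges uniformly to a map $\phi$, the maps $R_k$ converge to a rational map $S$, and $\phi\circ G=S\circ\phi$.
\end{enumerate}
\end{mthm}

Closeness here is only uniform. There is no bound on the dilatation of $G$ or on the size of its postcritical set. Our principal result is the following application.

\begin{mthm}\label{m2}
For each $d\ge2$ there are disjoint open subsets $\cL,\cO,\cM$ of $X_d\times X_d$, with dense union, such that the following hold.
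\begin{enumerate}
\item Every pair in $\cL$ has a closed loop of periodic rays.
\item Every typical pair in $\cO$ is topologically mateable but not conformally mateable. No Misiurewicz pair in $\cO$ is conformally mateable, although all Levy cycles of its formal mating are removable.
\item Every typical pair in $\cM$ is conformally mateable. For every Misiurewicz pair in $\cM$, all irreducible obstructions of the formal mating are removable Levy cycles.
\end{enumerate}
The sets $\cL$ and $\cM$ have positive $\mu_{\rm bif}\times\mu_{\rm bif}$ measure. The set $\cO$ is empty for $d=2$, and has positive measure for every $d\ge3$.
\end{mthm}

\begin{cor}\label{c:criterion}
Outside a closed nowhere dense subset of $X_d\times X_d$, a typical pair is conformally mateable if and only if it is a limit of conformally mateable Misiurewicz pairs.
\end{cor}

\begin{rem}
We do not know whether $\cL\cup\cO\cup\cM$ has full measure.
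\end{rem}

Several of our tools adapt known arguments. Lemma~\ref{l:nice} follows Rivera-Letelier's construction of nice sets \cite{RL}. Proposition~\ref{p:rigid} combines the method of Przytycki and Rohde \cite{PR} with McMullen's line field argument \cite{McMullen}. The use of Strebel differentials in \S\ref{s:finite} comes from \cite{DH}. The obstruction in the appendix is modelled on that of \cite{ST}.

\section{Proof of Main Theorem \ref{m1}}

\subsection{Perturbations of a tame map}\label{s:top}

In this subsection $H$ is tame, but not necessarily rational, and $\beta$ is a fixed point of $H$. Fix $\delta_0<s/2$, where $s$ is as in the definition of tameness. We take $\delta_0$ so small that maps close to $H$ send sets of diameter at most $\delta_0$ into balls of radius $1/2$. A chain is close to $H$ if all its members are.

\begin{lem}\label{l:coarse}
For each $c\in(0,\delta_0)$ there are $M\ge1$ and $\delta\in(0,c)$ such that the following hold for every chain sufficiently close to $H$ and every connected set $E$.
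\begin{enumerate}
\item[(a)] If $\diam G^n(E)\le\delta_0$ for some $n\ge M$, then $\diam E<c$.
\item[(b)] If $\diam G^n(E)\le\delta$ for some $n\ge0$, then $\diam E<c$.
\item[(c)] Every pullback of a disk of diameter at most $\delta$ is a disk.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $M$ so that $\diam H^n(E)\le2\delta_0$ with $n\ge M$ implies $\diam E<c$. Choose $\delta$ so that $\diam H^n(E)\le2\delta$ with $n<M$ implies the same. Require all compositions of $n\le 2M$ members of the chain to be within $\delta/2$ of $H^n$. Then (a) holds for $M\le n\le 2M$. It follows for larger $n$ by splitting $n$ into blocks of these lengths. Part (b) holds for $n<M$ by the choice of $\delta$, and for $n\ge M$ by (a).

For (c), it suffices by (b) to consider a component $W$ of $G_j^{-1}(D)$, where $D$ is a disk and both $D$ and $W$ have diameter less than $\delta_0$. Let $\Delta$ be the small disk bounded by a Jordan curve in $W$. The open set $G_j(\Delta)$ has its boundary in $D$, and is too small to contain the connected set $\CC\setminus D$. So $G_j(\Delta)\subset D$ and $\Delta\subset W$.
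\end{proof}

\begin{lem}\label{l:nice}
There are connected open neighbourhoods $B_0\Subset B_1\Subset B_2\Subset B_3$ of $\beta$ with the following properties, for every $G$ close to $H$. The set $B_3$ contains no critical point of $G$. There is a domain $V$ with $B_2\subset V\subset B_3$ such that no point of $\partial V$ ever maps into $V$.
\end{lem}

\begin{proof}
Since $\beta$ is conical, it is not critical. The local inverse $\iota$ of $H$ at $\beta$ satisfies $\iota^n\to\beta$ uniformly near $\beta$, because $H$ is expanding. So $\beta$ has a small connected open neighbourhood $D_0$ with $\iota(\overline{D_0})\subset D_0$. Put $D_n=\iota^n(D_0)$. Choose $n$ so large that $\diam D_{n-1}\le\delta_0$, and that connected sets which some iterate of $H$ maps into $D_{n-1}$ have diameter less than $\dist(D_1,\partial D_0)$. Let $B_i=D_{n+3-i}$. Continuity of the critical set gives the first assertion.

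We claim that
\begin{equation}\label{e:star}
\text{every $G$-pullback $E$ of $B_3$ of order $k\ge1$ which meets $B_2$ lies in $B_3$.}
\end{equation}
By Lemma~\ref{l:coarse}(a), we need only consider boundedly many $k$. For $G$ close to $H$ we then have $H^k(E)\subset D_{n-1}$. If the claim fails, $E$ contains a path $\alpha\subset\overline{D_n}$ from $D_{n+1}$ to $\partial D_n$. If $k\le n$, then $H^k(\alpha)$ meets $\partial D_{n-k}$, which lies outside $D_{n-1}$. If $k>n$, then $H^n(\alpha)$ joins $D_1$ to $\partial D_0$, contrary to the choice of $n$. This proves \eqref{e:star}.

Let $O_k=\bigcup_{j\le k}G^{-j}(B_2)$, so that $O_{k+1}=B_2\cup G^{-1}(O_k)$. By \eqref{e:star} and induction, each component of $O_k$ lies in a pullback of $B_3$, and the component containing $B_2$ lies in $B_3$. Let $V$ be the component of $O=\bigcup_kO_k$ containing $B_2$. Then $V\subset B_3$, and $\partial V$ lies in the forward invariant set $\CC\setminus O$.
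\end{proof}

It follows that if two pullbacks of $V$ meet, then the one of higher order is contained in the other.

We now fix constants. Choose $\kappa<\delta_0$ smaller than $\dist(B_0,\partial B_1)$ and $\dist(B_1,\partial B_2)$. Choose $\rho>0$ so that
\begin{itemize}
\item $10\rho\le\delta$, where $\delta$ is given by Lemma~\ref{l:coarse} for $c=\kappa$;
\item $B(\beta,2\rho)\subset B_0$;
\item $H$ has five postcritical points at mutual distances greater than $3\rho$.
\end{itemize}
From now on, all maps are taken close enough to $H$ for Lemma~\ref{l:nice} to hold, for Lemma~\ref{l:coarse} to hold with both $c=\kappa$ and $c=\rho$, and to have five postcritical points at mutual distances greater than $2\rho$. We write $M$ for the integer corresponding to $c=\rho$. Pullbacks of balls of radius at most $5\rho$ are now disks of diameter less than $\kappa$. Such a pullback of criticality $N$ covers its ball with degree at most $d^N$.

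\begin{prop}\label{p:conical}
Suppose that every critical point of $G$ lingers in $B_0$. Then every point is $5\rho$-conical. Moreover, there is $N$ such that every point which lingers in $B_1$ is $(5\rho,N)$-conical.
\end{prop}

\begin{proof}
Choose $T(\Lambda)$ so that each critical orbit has $\Lambda$ consecutive points in $B_0$ by time $T(\Lambda)$. By the choice of $\kappa$ we have the following observation. If $G^i(W_m(x,5\rho))$ contains a critical point and $i+T(\Lambda)\le m$, then the orbit of $x$ has $\Lambda$ consecutive points in $B_1$ between the times $i$ and $i+T(\Lambda)$. So if $x$ does not linger in $B_1$, then for some $\Lambda$ every $W_m(x,5\rho)$ has criticality at most $T(\Lambda)$.

Suppose that $x$ lingers in $B_1$, and let $n$ be arbitrary. Take $n+1$ consecutive points of its orbit in $B_1$, and let $L$ be the pullback of $V$ of order $n$ containing the first of them. The sets $G^i(L)$, $0\le i\le n$, meet $V$. They therefore lie in $V$ and contain no critical point.

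Let $k$ be the first time at which the orbit of $x$ enters $L$. The pullbacks of $L$ along $x,\dots,G^k(x)$ are pairwise disjoint, since an inclusion between two of them would give an earlier entry. So the pullback of $V$ of order $k+n$ containing $x$ has criticality at most $2d-2$.

Put $y=G^{k+n}(x)\in V$. If $W_l(y,5\rho)\not\subset V$, then this pullback meets $\partial V$, and so $y,\dots,G^l(y)$ all lie outside $B_1$. Hence there is a least $l\ge0$ with $W_l(y,5\rho)\subset V$. For this $l$, the points $G^i(y)$ with $i<l$ lie outside $B_1$. By the observation, $W_l(y,5\rho)$ has criticality at most $T(1)$. Thus $W_{k+n+l}(x,5\rho)$ has criticality at most $N=2d-2+T(1)$.
\end{proof}

Call a connected set $E$ \emph{confined} if $\diam G^n(E)\le\rho$ for all $n\ge0$. By Lemma~\ref{l:coarse}(a), it is enough to know this with $\delta_0$ in place of $\rho$. So the union $[x]$ of all confined sets containing $x$ is confined. The sets $[x]$ partition $\CC$ into continua.

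This partition is upper semicontinuous, because Hausdorff limits of confined continua are confined. No class separates the sphere. Indeed, a small complementary component of $[x]$ would lie in every disk $W_n(x,2\rho)$, so its union with $[x]$ would be confined. By Moore's theorem (see \cite{MP}), collapsing the classes gives a sphere.

Under the hypothesis of Proposition~\ref{p:conical}, compactness provides a point $b$ whose whole orbit lies in $\overline{B_0}$. We will use this point twice.

\begin{lem}\label{l:quotient}
Suppose that every critical point of $G$ lingers in $B_0$. Let $S$ be a rational map with $q\circ G=S\circ q$, where $q$ is a near-homeomorphism whose fibres are the classes $[x]$. Then $S$ is tame.
\end{lem}

\begin{proof}
The critical set of $S$ is the image of that of $G$, and the fibres of $q$ have diameter at most $\rho$. So $S$ has at least five postcritical points.

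Choose $s'$ so that the $q$-preimages of balls of radius $s'$ have diameter at most $2\rho$. The preimage of the $S$-pullback $W_n(q(x),s')$ is connected, so it lies in the $G$-pullback $W_n(x,5\rho)$. Thus $q(x)$ is $(s',N)$-conical whenever $x$ is $(5\rho,N)$-conical. If $q(x)$ has dense orbit, then the orbit of $x$ accumulates on $[b]$, and so $x$ lingers in $B_1$. Proposition~\ref{p:conical} now gives both conical conditions.

Finally, suppose that pullbacks of $s'$-balls of arbitrarily high order had diameter at least $c>0$. A Hausdorff limit of the closures of their $q$-preimages would be confined, and would have a $q$-image of diameter at least $c$. This is impossible.
\end{proof}

\begin{lem}\label{l:levy}
If $G$ is a Thurston map close to $H$, then all its Levy cycles are removable.
\end{lem}

\begin{proof}
Cut a curve of the cycle into $k$ arcs of diameter at most $\delta_0$. After $M$ degree one pullbacks along the cycle, the arcs have diameter less than $\rho$. They can then be merged into $\lceil k/2\rceil$ arcs of diameter at most $\delta_0$. Repeating this, we find that a curve of the cycle is isotopic to one of diameter less than $\rho$. Now apply Lemma~\ref{l:coarse}(c) and Proposition~\ref{p:removable}.
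\end{proof}

\subsection{Rigidity}\label{s:rigid}

For the rest of this section, $H=R$ is rational. Its Julia set is $\CC$, since it is expanding. So there is $\ell$ such that $R^\ell$ maps every ball of radius $\rho/2$ onto $\CC$ and has at least five critical values. Fix a compact neighbourhood $\mathcal K$ of $R$ in the space of rational maps, small enough for \S\ref{s:top} to apply. We also require that
\begin{equation}\label{e:onto}
\begin{gathered}
\text{every composition of $\ell$ maps in $\mathcal K$ has at least five critical values}\\
\text{and maps every ball of radius $\rho$ onto $\CC$.}
\end{gathered}
\end{equation}

Let $(S_j)$ be a chain in $\mathcal K$, and suppose that $W_m(z,3\rho)$ has criticality at most $N$. In a Riemann coordinate centred at $z$, the map $S^m$ on this pullback is a Blaschke product of degree at most $d^N$ fixing $0$. The Koebe theorem gives the following standard estimates, for $0<t\le2\rho$ and $r=\diam W_m(z,2\rho)$:
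\begin{equation}\label{e:shape}
B(z,c_{N,t}\,r)\subset W_m(z,t)\subset B(z,C_{N,t}\,r),\qquad c_{N,t}>0,\quad\lim_{t\to0}C_{N,t}=0.
\end{equation}
Also, the annulus $W_m(z,3\rho)\setminus\overline{W_m(z,2\rho)}$ has modulus bounded below in terms of $N$.

\begin{lem}\label{l:shrink}
Suppose that $W_m(z,4\rho)$ has criticality at most $N$ at times $m_1<\dots<m_k$ which are at least $M$ apart. Then $\diam W_{m_k}(z,4\rho)$ is at most a number depending only on $N$ and $k$, which tends to $0$ as $k\to\infty$.

In particular, let $E$ be a connected set containing a $4\rho$-conical point. If $\diam S^m(E)<4\rho$ for all $m$, then $E$ is a point.
\end{lem}

\begin{proof}
By Lemma~\ref{l:coarse}(a), $W_{m_{i+1}}(z,4\rho)\subset W_{m_i}(z,\rho)$. So the last pullback is surrounded, inside a disk of diameter less than $\kappa$, by $k-1$ nested annuli of definite modulus.
\end{proof}

\begin{lem}\label{l:ae}
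Suppose that every point is $4\rho$-conical for a chain $(S_j)$ in $\mathcal K$. For any sequence of points $z_j$, Lebesgue almost every $z$ satisfies $\liminf_j\dist(S^j(z),z_j)=0$.
\end{lem}

\begin{proof}
Fix $c>0$ and $j_0$. Let $Z$ be the set of $z$ with $\dist(S^j(z),z_j)\ge c$ for all $j\ge j_0$. Take $z\in Z$ and a large time $m$ of bounded criticality. By \eqref{e:onto}, the ball $B(S^m(z),2\rho)$ contains a ball of definite radius which the next $\ell$ maps send into $B(z_{m+\ell},c)$. By the Koebe theorem, $W_m(z,2\rho)\setminus Z$ then contains a ball of radius comparable to $\diam W_m(z,2\rho)$. These diameters tend to $0$, so $Z$ has no density point.
\end{proof}

We use the following criterion \cite{BKR}. For a homeomorphism $h$ of $\CC$, put
\[
\mathsf h(z)=\liminf_{r\to0}\frac{\sup\{\dist(h(z),h(w)):\dist(z,w)\le r\}}{\inf\{\dist(h(z),h(w)):\dist(z,w)\ge r\}}.
\]
If $\mathsf h$ is finite everywhere and essentially bounded, then $h$ is quasiconformal.

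\begin{prop}\label{p:rigid}
Let $(S_j)$ and $(S_j')$ be chains in $\mathcal K$. Suppose that, for $(S_j)$, every point is $4\rho$-conical and almost every point is $(4\rho,N_0)$-conical, for a fixed $N_0$. Let $h_j$ be homeomorphisms fixing $0,1,\infty$, with equicontinuous inverses, such that
\[
\|h_j-\id\|<\rho/2,\qquad h_{j+1}\circ S_j=S_j'\circ h_j .
\]
Then $h_0=\id$.
\end{prop}

\begin{proof}
We first show that $h_0$ is quasiconformal. Write $W'$ for pullbacks under $(S_j')$. Suppose that $W_m(z,4\rho)$ has criticality at most $N$. Then so does $W'_m(h_0(z),3\rho)$, which lies in its image under $h_0$.

Let $Q$ be the largest ball about $z$ in $W_m(z,\rho)$. By \eqref{e:shape}, $Q$ contains $W_m(z,t)$ for some $t=t(N)$. By equicontinuity, there is $t'=t'(N)$ with
\[
W'_m(h_0(z),t')\subset h_0(Q)\subset W'_m(h_0(z),2\rho).
\]
Now \eqref{e:shape} and Lemma~\ref{l:shrink} bound $\mathsf h(z)$ in terms of $N$. So $h_0$ is quasiconformal, and hence so is each $h_j$.

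Let $\mu_j$ be the line field given by the direction of the Beltrami coefficient of $h_j$, where that coefficient is non-zero. Then $\mu_j=S_j^*\mu_{j+1}$. Suppose that $h_0$ is not conformal, and let $z$ be a point at which $\mu_0$ is defined and approximately continuous.

Along a sequence of times $m$ of bounded criticality, take Riemann maps $g_m\colon(\D,0)\to(W_m(z,4\rho),z)$. Their images shrink to $z$, and after rescaling they form a compact family of univalent maps. Along a subsequence, $g_m^*\mu_0$ therefore converges locally in measure to a smooth non-singular line field $\nu$ on $\D$. We may also assume that $S^m\circ g_m$ converges to a proper map onto a ball of radius $4\rho$, and that $S_m,\dots,S_{m+2\ell-1}$ converge. Let $u=\lim S^{m+2\ell}\circ g_m$. By \eqref{e:onto}, $u$ maps a compact subset of $\D$ onto $\CC$ and has at least five critical values.

Suppose that $a,a'$ are regular points of $u$ with $u(a)=u(a')$. The germ $\tau$ with $\tau(a)=a'$ and $u\circ\tau=u$ is a limit of such germs for $S^{m+2\ell}\circ g_m$. These preserve $g_m^*\mu_0$, so $\tau$ preserves $\nu$. Hence $\nu$ descends to a smooth line field on the complement of a finite set of critical values of $u$.

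At a critical point of $u$, the local deck rotation preserves $\nu$, so it has order two. The line field on $\CC$ therefore has a singularity of index $1/2$ at every critical value of $u$, and no other singularity. By the Poincar\'e--Hopf theorem there are exactly four critical values, a contradiction. So $h_0$ is a M\"obius map fixing three points.
\end{proof}

\subsection{Stability of the iteration}

\begin{proof}[Proof of Main Theorem \ref{m1}(a)]
Fix $\eps'<\rho/2$ so that rational maps within $\eps'$ of $R$ belong to $\mathcal K$. By Lemma~\ref{l:factor}, it is enough to prove the bound on $\phi_k$ for all small $\eps$. We may assume that $\eps<\eps'$, and that every covering within $2\eps$ of $R$ factors as $S\circ h$ with $\|S-R\|\le\eps'$ and $\|h-\id\|\le\eps'$.

Suppose that the bound fails for a sequence $G_n\to R$. Let $k_n$ be the first index at which the iteration for $G_n$ has $\|\phi_{k}-\id\|\ge\eps$. Repeated use of Lemma~\ref{l:factor} shows that $k_n\to\infty$. We read this iteration backwards, putting $\psi_{n,j}=\phi_{k_n-j}^{-1}$ and $S_{n,j}=R_{k_n-j-1}$. Then
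\[
G_n\circ\psi_{n,j}=\psi_{n,j+1}\circ S_{n,j},\qquad S_{n,j}\in\mathcal K,\qquad\|\psi_{n,j}-\id\|\le\eps'.
\]

Given $c>0$, choose $m$ so that connected sets whose $R^m$-image has diameter at most $2\delta_0$ have diameter less than $c$. Choose $r$ so that compositions of $m$ maps in $\mathcal K$ send balls $Q$ of radius $r$ to sets of diameter at most $\delta_0/2$. Then $\diam G_n^m(\psi_{n,j}(Q))\le\delta_0$, and so $\diam\psi_{n,j}(Q)<c$ for large $n$. Since $r$ does not depend on $j$, we can pass to limits $\psi_j$ which form an equicontinuous family of near-homeomorphisms. Taking limits $S_j$ of the $S_{n,j}$ as well, we have
\[
R\circ\psi_j=\psi_{j+1}\circ S_j,\qquad\|\psi_j-\id\|\le\eps',\qquad\|\psi_0-\id\|\ge\eps.
\]

By continuity of the critical set, $\psi_j$ maps critical points of $S_j$ to critical points of $R$. Also, $\psi_0$ maps the pullback $W_m(z,4\rho)$ for $(S_j)$ into the pullback $W_m(\psi_0(z),5\rho)$ for $R$. So every point is $4\rho$-conical for $(S_j)$. A fibre of $\psi_0$ is connected, and its $S^m$-image lies in a fibre of $\psi_m$, which has diameter less than $\rho$. By Lemma~\ref{l:shrink}, $\psi_0$ is injective. The same argument applies to every $\psi_j$.

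By Lemma~\ref{l:ae}, almost every $R$-orbit is dense. Since $R$ is tame, Proposition~\ref{p:rigid} applies to the constant chain $R$, the chain $(S_j)$, and the maps $h_j=\psi_j^{-1}$. It gives $\psi_0=\id$, a contradiction.
\end{proof}

From now on, $G$ is so close to $R$ that $R_k\in\mathcal K$ and $\|\phi_k-\id\|<\rho/5$ for all $k$.

\subsection{Postcritically finite case}\label{s:finite}

We use the following form of Strebel's theorem \cite[\S\S20--21]{Strebel}. Consider a multicurve $\{\gamma_i\}$ on a finitely punctured sphere, and positive weights $v_i$. Among systems of disjoint annuli $A_i$ of these homotopy types, exactly one maximises $\min_i\operatorname{mod}(A_i)/v_i$. Its moduli are proportional to the $v_i$. It consists of the cylinders of a quadratic differential which is holomorphic except for possible simple poles at the punctures.

\begin{proof}[Proof of Main Theorem \ref{m1}(b)]
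Let $\Gamma=\{\gamma_i\}$ be an irreducible obstruction, and put $P_k=\phi_k(P_G)$. Let $r_k$ be the infimum of the diameters of disks whose boundary is isotopic, relative to $P_k$, to a curve of $\phi_k(\Gamma)$.

Suppose first that $\liminf r_k=0$. Then there is a side $D$ of a curve of $\Gamma$ such that, for suitable $k$, the disk $\phi_k(D)$ is isotopic to one of diameter less than $\rho$. By Lemma~\ref{l:coarse}(c), the preimages of this small disk under all the maps $R_k\circ\dots\circ R_{k+n-1}$ consist of disks. So all components of all $G^{-n}(D)$ are disks, and $\Gamma$ is a removable Levy cycle.

We now assume that $r_k\ge r>0$ for all $k$, and derive a contradiction. Let $(v_i)$ be a positive eigenvector for the leading eigenvalue $\lambda\ge1$ of $\Gamma$. Let $t_kv_i$ be the moduli of the extremal annuli for $\phi_k(\Gamma)$ in $\CC\setminus P_k$. Pull these annuli back by $R_k$, and merge parallel components. The Gr\"otzsch inequality gives $t_{k+1}\ge\lambda t_k$. Both complementary components of each annulus have diameter at least $r$, so the $t_k$ are bounded. Thus $\lambda=1$, and $t_k$ increases to a finite limit $t$.

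Choose $k_n\to\infty$ so that, for each $j\ge0$, the following all converge: the restriction of $\phi_{k_n+j}$ to $P_G$, the map $R_{k_n+j}$, and the uniformising maps of the extremal annuli at time $k_n+j$. The bound $r$ ensures that the last of these form normal families with univalent limits. We obtain finite sets $Q_j$, maps $S_j\in\mathcal K$, and disjoint annuli $A_{j,i}\subset\CC\setminus Q_j$ of moduli $tv_i$. The set $Q_j$ contains $S_j(Q_{j+1})$ and the critical values of $S_j$.

Any isotopy of curves in $\CC\setminus Q_j$ avoids $P_{k_n+j}$ for large $n$. So the core curves of the $A_{j,i}$ are pairwise non-isotopic. They are non-peripheral because $r>0$. The annuli $A_{j,i}$ are also extremal: a better system, after slight shrinking, would avoid $P_{k_n+j}$ and give $t_{k_n+j}>t$. Let $q_j$ be their Strebel differential.

Conversely, two fixed curves in $\CC\setminus Q_{j+1}$ which are isotopic relative to $P_{k_n+j+1}$ for large $n$ are isotopic relative to $Q_{j+1}$. To see this, keep just one marked point near each point of $Q_{j+1}$. Consequently the components of $S_j^{-1}(\bigcup_{i'}A_{j,i'})$ which are parallel to $A_{j+1,i}$ have total modulus at least $tv_i$. By uniqueness, merging them gives $A_{j+1,i}$, and equality holds in the Gr\"otzsch inequality. They are therefore straight subcylinders of $A_{j+1,i}$. It follows that $S_j^*q_j$ is a constant multiple of $q_{j+1}$.

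Let $n_j$ be the number of poles of $q_j$, so that $4\le n_j\le|P_G|$. Put $T=S_0\circ\dots\circ S_{j-1}$. Every non-critical $T$-preimage of a pole of $q_0$ is a pole of $q_j$. A critical point of local degree $e$ accounts for $e\le2(e-1)$ preimages, counted with multiplicity. So
\[
n_j\ge d^jn_0-2(2d^j-2)=4+d^j(n_0-4),
\]
and equality requires every critical value of $T$ to be a pole of $q_0$. As $n_j$ is bounded, $n_0=4$. In the same way $n_j=4$ for all $j$. Equality therefore holds, and $T$ has at most four critical values. For $j=\ell$ this contradicts \eqref{e:onto}.
\end{proof}

\subsection{Lingering case}

The next theorem contains part (c), and completes the proof of Main Theorem~\ref{m1}.

\begin{thm}\label{t:limit}
Suppose that every critical point of $G$ lingers in $B_0$. Then $\phi_k$ converges uniformly to a map $\phi$ whose fibres are the classes $[x]$. The maps $R_k$ converge to a rational map $S$, and $\phi\circ G=S\circ\phi$.
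\end{thm}

\begin{proof}
Fix $x$, and consider the finite chain $R_{k-1},R_{k-2},\dots,R_0$. For $m\le k$, its pullback $W_m(\phi_k(x),4\rho)$ lies between the $\phi_k$-images of the $G$-pullbacks $W_m(x,\rho)$ and $W_m(x,5\rho)$. Its criticality is at most that of the latter. Proposition~\ref{p:conical} and Lemma~\ref{l:shrink} show that the $\phi_k$ are equicontinuous at $x$.

Let $\Omega$ be the compact set of subsequential limits of $(\phi_k)$. Each $\phi^0\in\Omega$ extends to a sequence $\phi^j\in\Omega$ with
\[
\phi^{j+1}\circ G=S_j\circ\phi^j,\qquad S_j\in\mathcal K,
\]
where $\phi^j$ maps the critical set of $G$ onto that of $S_j$. Preimages of connected sets under $\phi^j$ are connected, so the comparison of criticalities persists. That is, $\phi^0(x)$ is $(4\rho,N)$-conical for $(S_j)$ whenever $x$ is $(5\rho,N)$-conical for $G$. By Lemma~\ref{l:shrink}, $\phi^0$ collapses confined sets. Conversely, its fibres are confined. So the fibres of every map in $\Omega$ are exactly the classes $[x]$.

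Apply Lemma~\ref{l:ae} with $z_j=S^j(\phi^0(b))$, where the orbit of $b$ lies in $\overline{B_0}$. For almost every $z=\phi^0(x)$, the orbit of $x$ then stays within $\rho$ of the orbit of $b$ for arbitrarily long stretches. So $x$ lingers in $B_1$. By Proposition~\ref{p:conical}, almost every $z$ is $(4\rho,N)$-conical for a single $N$.

Let $(\tilde\phi^j)$ be a second such sequence in $\Omega$. The maps $h_j=\tilde\phi^j\circ(\phi^j)^{-1}$ are well-defined homeomorphisms. They and their inverses are equicontinuous, because $\Omega$ induces a compact family of homeomorphisms from the space of classes to $\CC$. Proposition~\ref{p:rigid} gives $\tilde\phi^0=\phi^0$. So $\Omega$ consists of a single map $\phi$, and the other assertions follow from \eqref{e:iteration}.
\end{proof}

\section{Matings and the Proof of Main Theorem \ref{m2}}

\subsection{Pairs near a model}

A \emph{model} for a pair $(f,g)\in X_d\times X_d$ is a tame map $H$ such that $\pi\circ(f\uplus g)=H\circ\pi$ for some near-homeomorphism $\pi\colon\Sigma\to\CC$.

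\begin{thm}\label{t:local}
A pair with a model $H$ has an open neighbourhood $U$ in $X_d\times X_d$ with the following properties.
\begin{enumerate}
\item[(a)] Typical pairs in $U$ are topologically mateable. For Misiurewicz pairs in $U$, all Levy cycles are removable.
\item[(b)] Every conformally mateable pair in $U$, typical or Misiurewicz, has a rational model.
\item[(c)] If $H$ is rational, then typical pairs in $U$ are conformally mateable, and for Misiurewicz pairs in $U$ all irreducible obstructions are removable Levy cycles.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\beta$ be the $\pi$-image of the point $0$ of the equator, and fix constants as in \S\ref{s:top}. Let $\eta$ be a homeomorphism close to $\pi$. If $U$ is small, then for $(f,g)\in U$ and $F=f\uplus g$ we have
\[
\eta\circ F\approx\pi\circ F\approx H\circ\pi\approx H\circ\eta .
\]
So we can make $G=\eta\circ F\circ\eta^{-1}$ as close to $H$ as we wish, throughout $U$. The assertions about obstructions now follow from Lemma~\ref{l:levy} and Main Theorem~\ref{m1}(b). In the rest of the proof, $(f,g)$ is typical or Misiurewicz.

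\emph{Rays are confined.} Take $\delta$ from Lemma~\ref{l:coarse} with $c=\rho$. A compact subarc of a ray which avoids the two landing points has $F^n$-images of diameter tending to $0$, since they shrink towards the equator. So its $\eta$-image has a $G$-iterate of diameter at most $\delta$, and hence has diameter less than $\rho$. Since $F$ maps rays to rays, the $\eta$-image of each ray is confined. Therefore each ray class lies in a set $\eta^{-1}([x])$.

Suppose that a Misiurewicz pair in $U$ has a conformal mating $S$. Then $S$ is postcritically finite. It has no periodic critical point, since it is a factor of $m_d$ and so has a dense orbit. It has at least five postcritical points, since $G$ has five at mutual distances greater than $2\rho$. So $S$ is tame. This proves (b) for Misiurewicz pairs.

Now let $(f,g)$ be typical. The two ends of the ray of angle $0$ are fixed points of $F$, and their $\eta$-images lie in $B(\beta,2\rho)\subset B_0$. Every critical orbit accumulates on one of them. So every critical point of $G$ lingers in $B_0$.

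\emph{Each set $\eta^{-1}([x])$ is a single ray class.} Choose a finite set $A$ which cuts the equator into arcs whose $\eta$-images have diameter less than $\rho$. Suppose that $x$ is $(5\rho,N)$-conical, and that $\eta^{-1}([x])$ contains $k$ points of the equator. Take a large $m$ for which $W_m(x,5\rho)$ has criticality at most $N$. The set $m_d^{-m}(A)$ cuts the equator into closed arcs, and our $k$ points lie in $k$ disjoint ones. The $\eta$-images of these arcs lie in $W_m(x,5\rho)$. This pullback contains at most $d^N|A|$ points of $G^{-m}(\eta(A))$, so $k\le d^N|A|$.

Every point of $\Sigma$ lies on a ray, because both filled Julia sets are locally connected with empty interior. So $\eta^{-1}([x])$ is a connected finite union of rays, and is a single ray class.

We saw in \S\ref{s:top} that collapsing the classes $[x]$ gives a sphere, which proves (a). Lemma~\ref{l:quotient} proves (b), and Theorem~\ref{t:limit} proves (c).
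\end{proof}

\subsection{A dense set of pairs}\label{s:dense}

A \emph{critical portrait} of a Misiurewicz polynomial records, for each critical point, the angles of the rays which land there and map to a chosen ray at the critical value. We recall the following facts.
\begin{enumerate}
\item[(P1)] Every abstract critical portrait with strictly preperiodic angles is realised by a unique monic centred Misiurewicz polynomial, which depends continuously on the portrait \cite{BFH,Kiwi}. The \emph{generic} portraits, consisting of $d-1$ disjoint chords, are dense among all portraits \cite{DF}.
\item[(P2)] The landing of a periodic ray at a repelling point persists under perturbation in $X_d$.
\item[(P3)] If Misiurewicz polynomials converge to a Misiurewicz polynomial with only one critical portrait, then their portraits converge to it \cite{Kiwi}. The reason is that distinct points of the limiting Julia set are separated by persistent pairs of preperiodic rays.
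\end{enumerate}

Call a Misiurewicz pair \emph{separated} if its formal mating has at least five postcritical points and the following holds. The critical orbits of $f$ fall on one cycle, and those of $g$ fall on one cycle. The rays landing on these two cycles have different periods. Each of these periods is either $1$, or a prime which is not the period of any ray landing at a fixed point of $f$ or $g$.

\begin{lem}\label{l:separated}
Let $(f,g)$ be a separated pair with no closed loop of periodic rays. Then $F=f\uplus g$ has no Levy cycle, and $(f,g)$ has a model. If $F$ has no irreducible obstruction, the model can be taken rational.
\end{lem}

\begin{proof}
A Levy cycle of a formal mating gives a finite connected union of periodic rays which contains either a loop or two postcritical points \cite{Tan,ST}. Only the second case can arise here. All rays in the union have the same period. So the two points belong to the same cycle, and this period is a prime $p$.

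The whole cycle then lies in one ray class. This class is a finite tree of rays of period $p$, which $F$ maps to itself. It contains a fixed point of $F$. This is either a fixed point of $f$ or $g$, or a fixed angle on the equator, and both are excluded. So there is no Levy cycle.

Bartholdi and Dudko \cite{BD} proved that a Thurston map with no Levy cycle, not doubly covered by a torus endomorphism, is equivalent to an expanding one. In the absence of periodic critical points their notion of expansion is ours. Since $|P_F|\ge5$, we find that $F$ is equivalent to a tame map $H$. If there is no irreducible obstruction, Theorem~\ref{t:thurston} lets us take $H$ rational.

Finally, lift the equivalence to homeomorphisms $\chi_n$ with $\chi_n\circ F=H\circ\chi_{n+1}$. As $H$ is expanding, the tracks of the lifted isotopies from $\chi_n$ to $\chi_{n+1}$ shrink exponentially in a visual metric \cite[Chapter 11]{BM}; compare \cite{Shishikura}. So the $\chi_n$ converge to the required map $\pi$.
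\end{proof}

For a prime $p\ge5$, let $C_p$ be the $m_d$-cycle of the angle whose base $d$ expansion repeats the block $01\dots1$ of length $p$. Call a separated pair \emph{special} if each of its two polynomials has a generic portrait whose angles all have the same preperiod and fall on a cycle $C_p$.

Special pairs are dense in $X_d\times X_d$. Indeed, near a given Misiurewicz pair the periods of the rays at the fixed points are constant, by (P2). Choose two different primes $p\ge5$ larger than these periods. Angles of exact preperiod $n$ which fall on $C_p$ become dense as $n\to\infty$, so we can conclude by (P1).

\subsection{Proof of Main Theorem \ref{m2}}

\begin{proof}
Let $\cL$ be the interior of the set of pairs which have a closed loop of periodic rays. By (P2), it contains every Misiurewicz pair with such a loop. Let $\cT$ be the union of the neighbourhoods given by Theorem~\ref{t:local}, over all pairs and all their models. Let $\cM\subset\cT$ be the corresponding union over rational models, and put $\cO=\cT\setminus\overline{\cM}$.

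Typical pairs are dense, and those in $\cT$ are topologically mateable. So the open sets $\cL$ and $\cT$ are disjoint. By Lemma~\ref{l:separated}, every special pair belongs to $\cL\cup\cT$. Hence $\cL\cup\cO\cup\cM$ is dense.

Statement (1) holds by definition, and (3) is Theorem~\ref{t:local}(c). By Theorem~\ref{t:local}(b), a conformally mateable pair in $\cT$, typical or Misiurewicz, belongs to $\cM$. Together with Theorem~\ref{t:local}(a), this proves (2).

An obstructed Thurston map with two critical points has a Levy cycle \cite{Tan}. So for $d=2$, Lemma~\ref{l:separated} places every special pair in $\cL\cup\cM$, and $\cO$ is empty. The appendix shows that $\cL$ and $\cM$ are non-empty for all $d$, and that $\cO$ is non-empty for $d\ge3$. Since $X_d$ is the support of $\mu_{\rm bif}$, non-empty open sets have positive measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:criterion}]
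No Misiurewicz pair in $\cL\cup\cO$ is conformally mateable. A special pair in $\cM$ has no Levy cycle, and hence no irreducible obstruction. It is conformally mateable by Theorem~\ref{t:thurston} and the theorem of Rees and Shishikura \cite{Shishikura}. Such pairs are dense in $\cM$. So the criterion holds on $\cL\cup\cO\cup\cM$.
\end{proof}

\appendix

\section{Examples in the Three Regions}

We exclude loops of rays by means of the following lemma.

\begin{lem}\label{l:noloop}
Let $g$ be a unicritical Misiurewicz polynomial with portrait $m_d^{-1}(\theta_g)$. Let $I$ be an open arc containing $\theta_g$ and one of its preimages. Then two distinct periodic rays of $g$ whose orbits avoid $I$ cannot land together.
\end{lem}

\begin{proof}
Suppose that they do. Their angles lie in one component of the complement of the portrait. The arc between them in this component misses $I$, since otherwise it would contain $I$. Its image is an arc $d$ times as long. This image misses $\theta_g$, and hence misses $I$. The same argument applies to the image rays, so the length grows forever, which is impossible.
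\end{proof}

In particular, if all periodic angles landing at biaccessible points of $f$ avoid $I$, then $(f,g)$ has no loop of periodic rays. Recall that periodic biaccessible points lie in the Hubbard tree.

\subsection{The regions $\cL$ and $\cM$}

\begin{ex}
A Misiurewicz polynomial $f$ has $d$ repelling fixed points but only $d-1$ fixed rays. So some fixed point is biaccessible. If $g(z)=\overline{f(\bar z)}$, then two rays at this point form a loop in $f\uplus g$. Thus $(f,g)\in\cL$.
\end{ex}

\begin{ex}
Let $f$ be a unicritical Misiurewicz polynomial whose portrait falls on $C_p$, where $p$ exceeds the ray periods at its fixed points. Such maps exist by the argument of \S\ref{s:dense}. The ray of angle $0$ lands at an endpoint of the Julia set outside the Hubbard tree. So a short arc $I=(0,c)$ contains no angle landing on the tree, and no angle of period $p$.

Choose $g$ in the same way, with a different large prime and with $\theta_g\in I$. By Lemma~\ref{l:noloop}, no fixed point of $g$ has rays of period $p$, and there is no loop of periodic rays. By Lemma~\ref{l:separated} there is no Levy cycle. The formal mating has two critical points, so it is unobstructed \cite{Tan}. Hence $(f,g)\in\cM$.
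\end{ex}

\subsection{The region $\cO$}

Let $d\ge3$. Put $\omega=1/(d-1)$, a fixed angle, and $\theta=\omega/d$. Consider the portraits
\[
\Theta_f=\Big\{\big\{\tfrac{\theta+1}d,\dots,\tfrac{\theta+d-1}d\big\},\ \big\{\tfrac{\omega-1}d,\tfrac\omega d\big\}\Big\},\qquad\Theta_g=\big\{m_d^{-1}(\theta)\big\},
\]
and the arcs
\[
E_a=\big(\tfrac{\theta+1}d,\tfrac{\theta+2}d\big)\ni\omega,\qquad E_b=\big(\tfrac{\theta-1}d,\tfrac{\theta+1}d\big)\ni\theta .
\]
An angle $t$ \emph{follows} a word $w_0\dots w_{n-1}$ in the letters $a,b$ if $m_d^i(t)\in E_{w_i}$ for each $i$. A word is \emph{admissible} if it does not contain $aa$.

\begin{prop}\label{p:obstructed}
Let $(f,g)$ be a special pair whose portraits are sufficiently close to $\Theta_f$ and $\Theta_g$. Then $F=f\uplus g$ has an irreducible obstruction which is not a removable Levy cycle.
\end{prop}

\begin{proof}
\emph{Polygons.} The \emph{legs} of $f$ and $g$ are the closed external rays at the forward images of the angles in their portraits. No postcritical point is critical, since the preperiods in each portrait agree. The rays of $C_p$ land at distinct points, since $p$ is prime and these points are not fixed. Hence the legs are disjoint slits, one ending at each point of $P_F$.

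A \emph{polygon} is a closed curve with finitely many vertices on the equator, whose sides lie alternately in the two hemispheres and avoid the legs. Its list of vertices, with the sides labelled by hemispheres, determines its homotopy class in $\Sigma\setminus P_F$. A \emph{move} slides a vertex along the equator, or inserts or deletes two equal consecutive vertices. A sequence of moves gives a homotopy which crosses only those postcritical points whose angles are swept by the vertices.

Let $J\ni\theta$ and $Z\ni\omega$ be short open arcs, to be chosen below, with $m_d(J)\subset Z$. For portraits close to $\Theta_f$ and $\Theta_g$, one critical value angle of $f$ lies in $Z$, together with its image. All the other critical value angles lie in $J$.

Consider a polygon with vertices outside $J\cup Z$. The lifts of its sides do not cross the rays of the portraits. So in either hemisphere, the two preimages in $E_a$ of the ends of a side are joined to each other. The same holds for every other component of the complement of $m_d^{-1}(\theta)$ outside $E_b$. Thus the polygon has an \emph{$a$-lift} of degree one with vertices in $E_a$, and a \emph{$b$-lift} of total degree two with vertices in $E_b$. Moves which avoid $J\cup Z$ lift to moves.

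\emph{The first lifts.} Fix irrational angles $u<\omega<u'$ close to $\omega$, and let $\gamma$ be the polygon with these two vertices. Its $a$-lift $\gamma_a$ has vertices $(u+1)/d<\omega<(u'+1)/d$. Its $b$-lift $\gamma_b$ has vertices
\[
\tfrac{u-1}d<\tfrac{u'-1}d<\tfrac ud<\tfrac{u'}d .
\]
The sides in the hemisphere of $g$ join the first two and the last two. Those in the hemisphere of $f$ join the middle two and the outer two. So $\gamma_b$ is a single curve, and $\theta$ lies between its last two vertices.

We can turn $\gamma_b$ into $\gamma$ by sliding the middle two vertices together, deleting them, and sliding the remaining two. We can turn $\gamma_a$ into $\gamma$ by sliding alone. The set $Y$ of angles swept by these moves, including all the vertices, is compact and avoids $\theta$ and $\omega$. It does not depend on the pair.

Now choose $J$ and $Z$ so short that $m_d^i(J\cup Z)$ misses $Y$ for $i=0,1,2$, that all angles in $J$ follow $baa$, and that all angles in $Z$ follow $aaa$. Then for every admissible word $w$, the set
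\[
Y_w=\{t: t\text{ follows }w\text{ and }m_d^{|w|}(t)\in Y\}
\]
is disjoint from $J\cup Z$.

\emph{Iterated lifts.} For a letter $x$, let $\gamma_{xw}$ be the $x$-lift of $\gamma_w$. Lift the moves above repeatedly. By induction on the length of an admissible word $w$, the polygon $\gamma_w$ is joined to $\gamma_{wa}$ and to $\gamma_{wb}$ by moves which sweep only $Y_w$.

Passing through the prefixes of $w$, we join $\gamma$ to $\gamma_w$ by moves avoiding $J\cup Z$. So $\gamma_w$ is a single component of $F^{-|w|}(\gamma)$, and it is isotopic to $\gamma$ relative to the critical values of $F^2$. It is non-peripheral, since each of $J$ and $Z$ contains postcritical angles of both $f$ and $g$.

Every postcritical angle falls on a cycle $C_p$, which has two consecutive points in $E_a$. So for large $n$, no postcritical angle follows an admissible word of length $n$. For such a word $w$, the curves $\gamma_w$, $\gamma_{wa}$ and $\gamma_{wb}$ are then isotopic relative to all of $P_F$.

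\emph{The obstruction.} The curves $\gamma_w$, with $w$ admissible of length $n$, are disjoint. Let $\Gamma$ contain one of them from each isotopy class. Each $\gamma_w$ has the preimage $\gamma_{bw}$, of degree two. If $w$ begins with $b$, we also use the preimage $\gamma_{aw}$, of degree one. Deleting the last letter shows that these preimages are again isotopic to curves of $\Gamma$.

Give a word the value $1$ if it begins with $a$, and $2$ if it begins with $b$. Since
\[
1=\tfrac12\cdot2\qquad\text{and}\qquad2=\tfrac12\cdot2+1\cdot1,
\]
weighted pullback preserves the total value. So the powers of the matrix of $\Gamma$ do not tend to zero, and $\Gamma$ contains an irreducible obstruction.

It remains to check that this obstruction is not removable. Let $D_J$ and $D_Z$ be the sides of $\gamma$ containing $J$ and $Z$. The disk $D_Z$ contains only one critical value, and its preimage consists of $d-1\ge2$ disks. So $F^{-1}(D_J)$ is connected and is not a disk. One component of $F^{-1}(D_Z)$ is the side of $\gamma_b$ containing $J$. By the same reasoning, the preimage of that component is not a disk. Thus each side of $\gamma$ has a non-disk preimage component under $F$ or $F^2$. The same holds for every curve of $\Gamma$, and Proposition~\ref{p:removable} finishes the proof.
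\end{proof}

\begin{prop}
For $d\ge3$, the set $\cO$ is non-empty.
\end{prop}

\begin{proof}
Let $f_0$ realise $\Theta_f$. The rays of angles $(\omega-1)/d$ and $\omega/d$ land at a critical point. The other critical point and the landing point of the ray $\omega$ lie on the same side of this pair of rays, and these three points span the Hubbard tree. So periodic angles landing at biaccessible points of $f_0$ avoid the arc $I=(\frac{\omega-1}d,\frac\omega d)$.

Choose a unicritical polynomial $g_0$ with $\theta_{g_0}$ slightly smaller than $\theta$ and falling on $C_p$, where $p$ is a prime large enough to make $(f_0,g_0)$ separated. Both $\theta_{g_0}$ and $\theta_{g_0}/d$ lie in $I$. By Lemmas~\ref{l:noloop} and~\ref{l:separated}, we have $(f_0,g_0)\in\cT$.

For both $f_0$ and $g_0$, the portrait separates the fixed angles from one another. So the ray $\omega$ lands alone, and this persists nearby. By (P1), we can choose $(f_1,g_1)\in\cT$ with generic portraits, close to those of $f_0$ and $g_0$, whose angles all have the same preperiod and fall on $\omega$. Exactly one ray lands at each critical value of $f_1$ and $g_1$, so each of these polynomials has only one portrait.

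By (P3), Proposition~\ref{p:obstructed} applies to all special pairs near $(f_1,g_1)$. So none of them lies in $\cM$. Since special pairs are dense and $\cM$ is open, a neighbourhood of $(f_1,g_1)$ is disjoint from $\cM$. Hence $(f_1,g_1)\in\cO$.
\end{proof}

\begin{thebibliography}{BEK+12}

\bibitem[AR16]{AR} M.~Aspenberg and P.~Roesch. Newton maps as matings of cubic polynomials. \emph{Proc. Lond. Math. Soc. (3)}, 113:77--112, 2016.

\bibitem[AY09]{AY} M.~Aspenberg and M.~Yampolsky. Mating non-renormalizable quadratic polynomials. \emph{Comm. Math. Phys.}, 287:1--40, 2009.

\bibitem[BKR07]{BKR} Z.~Balogh, P.~Koskela, and S.~Rogovin. Absolute continuity of quasiconformal mappings on curves. \emph{Geom. Funct. Anal.}, 17:645--664, 2007.

\bibitem[BD18]{BD} L.~Bartholdi and D.~Dudko. Algorithmic aspects of branched coverings IV/V. Expanding maps. \emph{Trans. Amer. Math. Soc.}, 370:7679--7714, 2018.

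\bibitem[BFH92]{BFH} B.~Bielefeld, Y.~Fisher, and J.~Hubbard. The classification of critically preperiodic polynomials as dynamical systems. \emph{J. Amer. Math. Soc.}, 5:721--762, 1992.

\bibitem[BM17]{BM} M.~Bonk and D.~Meyer. \emph{Expanding Thurston Maps}. Math. Surveys Monogr. 225, Amer. Math. Soc., 2017.

\bibitem[BEK+12]{Questions} X.~Buff, A.~Epstein, S.~Koch, D.~Meyer, K.~Pilgrim, M.~Rees, and Tan~L. Questions about polynomial matings. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 21:1149--1176, 2012.

\bibitem[CT11]{CT} G.~Cui and Tan~L. A characterization of hyperbolic rational maps. \emph{Invent. Math.}, 183:451--516, 2011.

\bibitem[DH93]{DH} A.~Douady and J.~H. Hubbard. A proof of Thurston's topological characterization of rational functions. \emph{Acta Math.}, 171:263--297, 1993.

\bibitem[DF08]{DF} R.~Dujardin and C.~Favre. Distribution of rational maps with a preperiodic critical point. \emph{Amer. J. Math.}, 130:979--1032, 2008.

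\bibitem[HT04]{HT} P.~Ha\"issinsky and Tan~L. Convergence of pinching deformations and matings of geometrically finite polynomials. \emph{Fund. Math.}, 181:143--188, 2004.

\bibitem[Kiw05]{Kiwi} J.~Kiwi. Combinatorial continuity in complex polynomial dynamics. \emph{Proc. Lond. Math. Soc. (3)}, 91:215--248, 2005.

\bibitem[Luo21]{Luo} Y.~Luo. On geometrically finite degenerations II: convergence and divergence. arXiv:2102.00357.

\bibitem[McM94]{McMullen} C.~T. McMullen. \emph{Complex Dynamics and Renormalization}. Princeton University Press, 1994.

\bibitem[MP12]{MP} D.~Meyer and C.~L. Petersen. On the notions of mating. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 21:839--876, 2012.

\bibitem[Par24]{Park} I.~Park. Levy and Thurston obstructions of finite subdivision rules. \emph{Ergodic Theory Dynam. Systems}, 44, 2024.

\bibitem[PR99]{PR} F.~Przytycki and S.~Rohde. Rigidity of holomorphic Collet--Eckmann repellers. \emph{Ark. Mat.}, 37:357--371, 1999.

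\bibitem[RL07]{RL} J.~Rivera-Letelier. A connecting lemma for rational maps satisfying a no-growth condition. \emph{Ergodic Theory Dynam. Systems}, 27:595--636, 2007.

\bibitem[Sha19]{SharlandI} T.~Sharland. Matings of cubic polynomials with a fixed critical point, Part I: Thurston obstructions. \emph{Conform. Geom. Dyn.}, 23:205--220, 2019.

\bibitem[Sha22]{SharlandII} T.~Sharland. Matings of cubic polynomials with a fixed critical point. Part II: $\alpha$-symmetry of limbs. arXiv:2205.03506.

\bibitem[Shi00]{Shishikura} M.~Shishikura. On a theorem of M.~Rees for matings of polynomials. In \emph{The Mandelbrot Set, Theme and Variations}, pages 289--305. Cambridge University Press, 2000.

\bibitem[ST00]{ST} M.~Shishikura and Tan~L. A family of cubic rational maps and matings of cubic polynomials. \emph{Experiment. Math.}, 9:29--53, 2000.

\bibitem[Str84]{Strebel} K.~Strebel. \emph{Quadratic Differentials}. Springer, 1984.

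\bibitem[Tan92]{Tan} Tan~L. Matings of quadratic polynomials. \emph{Ergodic Theory Dynam. Systems}, 12:589--620, 1992.

\bibitem[YZ01]{YZ} M.~Yampolsky and S.~Zakeri. Mating Siegel quadratic polynomials. \emph{J. Amer. Math. Soc.}, 14:25--78, 2001.

\bibitem[You48]{Youngs} J.~W.~T. Youngs. Homeomorphic approximations to monotone mappings. \emph{Duke Math. J.}, 15:87--94, 1948.

\end{thebibliography}

\end{document}
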